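\documentclass{amsart}
\usepackage{amssymb,amscd}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
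\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\hofib}{hofib}
\DeclareMathOperator*{\holim}{holim}

\title[Diffeomorphism groups of 4-manifolds]{On homotopy groups of diffeomorphism groups of 4-manifolds: cabled families of arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact oriented smooth 4-manifold with infinite fundamental group. We show that if two immersed spheres in $M$ have nonzero intersection number, then infinitely many homotopy groups of $\Diff_\partial(M)$ and of $\Homeo_\partial(M)$ are not finitely generated. For an arbitrary fundamental group, one sphere that is nonzero in rational homology already prevents the identity components of these groups from being homotopy equivalent to finite complexes. The classes are built from $p$-fold cables of a loop of embedded arcs, and are detected by $p$-torsion in algebraic $K$-theory.
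\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a closed surface, and for a closed spherical or hyperbolic 3-manifold, the identity component of the diffeomorphism group has the homotopy type of a compact Lie group (see \cite{BK} and the references there). In high dimensions it often fails to have the homotopy type of any finite complex \cite{ABK}. Its homotopy groups are finitely generated if the dimension is even and at least six and the fundamental group is finite \cite{BKK}, while for infinite fundamental groups pseudoisotopy theory is a source of infinitely generated groups \cite{HW}.

In dimension four one has instead families of embedded arcs and circles. Kosanovi\'c \cite{K-Dax}, building on \cite{Dax,KT}, describes the fundamental groups of these embedding spaces for an arbitrary oriented 4-manifold in terms of the Dax invariant. Such families give diffeomorphisms of every 4-manifold \cite{K-graspers}, but it is hard to decide when these are nontrivial. Intersecting spheres are a particular difficulty, since they impose relations on the classes that the Dax invariant detects.

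Here we obtain nontrivial families of diffeomorphisms in the presence of such spheres. We make no assumption on the smooth structure, on the kind of fundamental group, or on the existence of embedded spheres. The results are stated in Section~\ref{intro:diff} and the construction is described in Section~\ref{intro:cables}.

\subsection{Diffeomorphisms}\label{intro:diff}
Throughout, $M$ is a compact connected oriented smooth 4-manifold, possibly closed, and $\pi=\pi_1M$. We write $\Diff_\partial(M)$, $\Homeo_\partial(M)$ and $\aut_\partial(M)$ for its diffeomorphisms, homeomorphisms and homotopy automorphisms fixing the boundary. The letter $p$ always denotes a prime with
\[
 p\geq7,\qquad p\equiv 3\pmod 4 .
\]

\begin{mainthm}\label{thm:A}
Assume that $\pi$ is infinite and that two classes in $\pi_2M$ have intersection number $n\neq0$. Then $\pi_p\Diff_\partial(M)$ and $\pi_p\Homeo_\partial(M)$ are not finitely generated for any $p$ not dividing $n$.
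\end{mainthm}

\begin{mainthm}\label{thm:B}
Let $\pi$ be arbitrary, and assume that the Hurewicz map $\pi_2M\to H_2(M;\Q)$ is nonzero. Then neither the identity component of $\Diff_\partial(M)$ nor that of $\Homeo_\partial(M)$ is weakly equivalent to a finite complex. In particular, neither is weakly equivalent to a Lie group.
\end{mainthm}

For closed $M$ the assumptions on spheres hold if $b_2(M)>2b_2(\pi)$ and $b_2(M)>b_2(\pi)$ respectively. So for each fixed fundamental group they can fail only in a bounded range of Euler characteristics. Theorem~\ref{thm:A} shows, for instance, that $\pi_7\Diff(N\#\CP^2)$ is not finitely generated for \emph{every} closed oriented $N$ with infinite fundamental group.

Let us compare this with earlier work. Watanabe \cite{Wat} disproved the Smale conjecture for $S^4$. Budney and Gabai found infinitely generated groups of mapping classes for $S^1\times D^3$, $S^1\times S^3$ and hyperbolic manifolds \cite{BG1,BG2}. Gauge theory gives infinite generation for many particular manifolds, by means of topologically trivial families; see the survey \cite{Konno}. Closest to us are Igusa \cite{Igusa} and Singh \cite{Singh}, who realise in dimension four the second Hatcher--Wagoner obstruction attached to a loop and a sphere; see also \cite{FGHK}, and \cite{GN,Cha} for homeomorphisms. Those papers concern $\pi_0$. Our classes depend on the same data, a loop and a sphere, and can be viewed as $p$-th powers of theirs.

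\subsection{Cabled families}\label{intro:cables}
Both theorems follow from one statement. Fix a surjection $\pi\to Q$ and classes $\beta\in H^2(M;\Z[Q])$ and $a\in\pi_2M$, and write $\langle\beta,a\rangle=\sum_{k\in Q}n_kk$. For $\gamma\in\pi$, using the same letter for its image in $Q$, put
\begin{equation}\label{eq:v}
 v(\gamma)=\sum_{k\in Q}n_k\big([k^{-1}\gamma k]+[k^{-1}\gamma^{-1}k]\big)\in\F_p[Q].
\end{equation}

\begin{mainthm}\label{thm:C}
Assume one of the following:
\begin{enumerate}
\item[(i)] $\beta$ is Poincar\'e dual to an immersed sphere in $M$;
\item[(ii)] $Q=1$ and $H_*(M;\Z)$ has no $p$-torsion.
\end{enumerate}
Then there are classes $\Xi_\gamma\in\pi_p\Diff_\partial(M)$ for $\gamma\in\pi$, trivial in $\pi_p\aut_\partial(M)$, such that for finite integer combinations
\[
 \sum m_\gamma\Xi_\gamma=0\ \text{ in }\pi_p\Homeo_\partial(M)\otimes\Z_{(p)}
 \quad\Longrightarrow\quad
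 \sum m_\gamma v(\gamma)=0 .
\]
\end{mainthm}

To construct $\Xi_\gamma$ we start from a pair of handles of indices 1 and 2, attached near a figure eight. One circle of the figure eight represents $\gamma$, and the other moves in a loop that sweeps out a multiple of $a$. We replace the figure eight by a $p$-fold cyclic cover embedded next to it. Its strands stay parallel during the sweep, so the double points of $a$ cause no collisions.

We then let the embedding of the cover vary over a skeleton of $B\Z/p$. Multiple disjunction \cite{GK} allows this over the $(p-1)$-skeleton. Our invariant lives on the next cell, so the main geometric task is to extend the family of 4-manifolds over it. We compute the obstruction using Dax's description of loops of arcs, and remove it using an involution of a neighbourhood of the immersed sphere.

The invariant is the parametrised Whitehead torsion of Dwyer, Weiss and Williams \cite{DWW,Steimle}, projected to the $p$-th stage of a Taylor tower computed by Lindenstrauss and McCarthy \cite{LM1,LM2}. The cyclic matrices that appear go back to Carlsson, Cohen, Goodwillie and Hsiang \cite{CCGH}, and multiplying a unit by homology classes of a cyclic group is modelled on Soul\'e's cyclotomic elements \cite{Soule}.

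\subsection*{Outline}
Section~\ref{sec:appl} deduces Theorems~\ref{thm:A} and~\ref{thm:B} from Theorem~\ref{thm:C} and gives examples. Section~\ref{sec:torsion} defines the invariant, and Section~\ref{sec:cables} constructs the classes and evaluates it on them; in both the boundary is nonempty. Section~\ref{sec:closed} completes the proof of Theorem~\ref{thm:C}, including the closed case.

\section{Applications}\label{sec:appl}

\subsection{Infinite fundamental groups}
Take $Q=\pi$ and let $\beta$ be dual to $b\in\pi_2M$. Then $\sum n_kk$ is the equivariant intersection number of $a$ and $b$.

\begin{lemma}\label{lem:infinite}
If $v(\gamma)\neq0$ for infinitely many $\gamma$, then $\pi_p\Diff_\partial(M)$ and $\pi_p\Homeo_\partial(M)$ are not finitely generated.
\end{lemma}
\begin{proof}
Each element of $\pi$ lies in the support of only finitely many $v(\gamma)$, so these span an infinite-dimensional vector space. By Theorem~\ref{thm:C} the subgroup generated by the $\Xi_\gamma$, in either of the two abelian groups, surjects onto this space.
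\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Every $v(\gamma)$ has augmentation $\pm2n\neq0$ in $\F_p$.
\end{proof}

\begin{cor}
If $M$ is closed, $\pi$ is infinite and $\max(b^+(M),b^-(M))>b_2(\pi)$, then the conclusion of Theorem~\ref{thm:A} holds for almost all $p$.
\end{cor}
\begin{proof}
By Hopf's exact sequence the spherical classes span a subspace of codimension $b_2(\pi)$ in $H_2(M;\Q)$. It meets a maximal definite subspace of the larger dimension nontrivially.
\end{proof}

This covers all closed manifolds with $b_2>0$ and nontrivial free fundamental group. For many groups it is enough that the equivariant intersection form is nonzero.

\begin{cor}
Let $\pi$ be acylindrically hyperbolic with no nontrivial finite normal subgroup. If the equivariant intersection form on $\pi_2M$ is nonzero, then the conclusion of Theorem~\ref{thm:A} holds for almost all $p$.
\end{cor}
\begin{proof}
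Choose $a$ and $b$ with some $n_k\neq0$, and let $p\nmid n_k$. By \cite[\S5]{HO}, finitely many nontrivial elements of $\pi*\langle x\rangle$ can be kept nontrivial by a substitution $x\mapsto\gamma\in\pi$. Hence outside any finite set there is a $\gamma$ for which the elements $k^{-1}\gamma^{\pm1}k$ with $n_k\neq0$ are all distinct. Then $v(\gamma)\neq0$, and Lemma~\ref{lem:infinite} applies.
\end{proof}

\subsection{Finite complexes}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $Q=1$ and choose $a$ and $\beta$ with $\langle\beta,a\rangle=n\neq0$. Then $v(1)=2n$, so by Theorem~\ref{thm:C} both groups have $\pi_p\otimes\Z_{(p)}\neq0$ for infinitely many $p$.

Suppose that a connected topological group $H$ is weakly equivalent to a finite complex. By Hopf's theorem there is a rational equivalence from a finite product of odd spheres to $H$. Both spaces have finitely generated total homology, so this map is a $p$-local equivalence for almost all $p$. Homotopy groups of spheres have no $p$-torsion below degree $2p$, and so $\pi_pH\otimes\Z_{(p)}=0$ for all large $p$.
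\end{proof}

In particular, for closed $M$ with $b_2(M)>b_2(\pi)$ no Riemannian metric has isometry group weakly equivalent to $\Diff(M)$.

\subsection{Open problems}
Our method does not reach all 4-manifolds. It gives nothing when every $v(\gamma)$ vanishes, for example when $M$ is aspherical.

\begin{question}
Do Theorems~\ref{thm:A} and~\ref{thm:B} hold for closed $M$ without any assumption on spheres, allowing other degrees in the former?
\end{question}
\begin{question}
The invariant of $\Xi_\gamma$ is killed by $p$. What is the order of $\Xi_\gamma$ itself?
\end{question}

\section{Parametrised torsion}\label{sec:torsion}
In this section and the next, $X$ is a compact connected oriented smooth 4-manifold with a basepoint in its nonempty boundary.

\subsection{The torsion}
Let $\cS(X)$ be the space of compact smooth manifolds $X'$ with a homotopy equivalence $X'\to X$ that is a diffeomorphism near the boundary. Define $\cS^{top}(X)$ in the same way. The base component of the latter is a component of the homotopy quotient $\aut_\partial(X)/\Homeo_\partial(X)$, so
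\[
 \cK(X):=\ker\big(\pi_p\Homeo_\partial(X)\to\pi_p\aut_\partial(X)\big)
\]
is the cokernel of $\pi_{p+1}\aut_\partial(X)\to\pi_{p+1}\cS^{top}(X)$.

For a connected based space $Z$ let $A(Z)$ be the $K$-theory spectrum of $\mathbb S[\Omega Z]$. Let $\Wh(Z)$ be the cofibre of the assembly map $Z_+\wedge A(*)\to A(Z)$, and put $\cW(Z)=\Omega^{\infty+1}\Wh(Z)$. A map $\psi\colon E\to Z$ from a compact manifold gives a perfect module $C(E)=\Sigma^\infty_+\hofib(\psi)$. By \cite{DWW} its class lifts along the assembly map, continuously in bundles of compact topological manifolds. A homotopy equivalence $X'\to X$ thus gives two lifts of one point, and their difference is the \emph{parametrised Whitehead torsion}
\[
 \tau\colon\cS(X)\to\cS^{top}(X)\to\cW(X).
\]
The lifts are additive under gluing, and $\tau$ satisfies the sum and composition formulae in families \cite{Steimle}. We use additivity in the following form.
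\begin{itemize}
\item[$(*)$] Attaching handles changes the lift by the signed sum of the centres of the handles. This sum is joined to the class of the relative module by the additivity path of the handle filtration. The same holds in families in which a finite group permutes the handles.
\end{itemize}

\subsection{The $p$-th layer}
Fix a group $Q$ and put $R=\Z_{(p)}[Q]$. For a connected based space $Y$ let
\[
 Z_Y=BQ\vee\Sigma Y,\qquad R_Y=\Z_{(p)}[\Omega Z_Y],\qquad
 F(Y)=\mathrm{cofibre}\big(K(R)\to K(R_Y)\big),
\]
and abbreviate $Z=Z_{S^1}=BQ\vee S^2$. By James's theorem $R_Y$ is the tensor algebra over $R$ on the bimodule $J_Y=R\otimes\wt\Z[Y]\otimes R$. If $Y$ is a wedge of circles, this is the graded ring freely generated by $R$ and one \emph{letter} of degree 1 for each circle.

Write $P_n$ and $D_n$ for the stages and layers of the Taylor tower \cite{Goodwillie}. Lindenstrauss and McCarthy (\cite[Thm.~3.1]{LM2} together with \cite{LM1}) show that
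\begin{equation}\label{eq:LM}
 D_nF(Y)\simeq\Sigma\,\THH\big(R;J_Y^{\otimes_Rn}\big)_{hC_n},
\end{equation}
where $C_n$ rotates the factors. Define
\[
 \Gamma(Y)=\pi_{p+2}P_pF(Y),\qquad\Gamma=\Gamma(S^1).
\]

\begin{lemma}\label{lem:Gamma}
For a finite wedge of circles $Y$ we have
\[
 \Gamma(Y)\cong\pi_{p+2}D_pF(Y)\cong H_1\big(C_p;(R\otimes H_1Y)^{\otimes p}\big)\cong\F_p[Q]\otimes H_1Y .
\]
An element of $\Gamma(Y)$ vanishes if it does so after projecting $Y$ to each single circle. A reflection of $S^1$ acts on $\Gamma$ by $-1$.
\end{lemma}
\begin{proof}
The bimodule $J_Y^{\otimes_Rn}$ is free and concentrated in degree $n$. So the spectrum $\THH(R;J_Y^{\otimes_Rn})$ is a sum of copies of $\Sigma^n\THH(\Z_{(p)})$, with $\pi_n=(R\otimes H_1Y)^{\otimes n}$. By B\"okstedt's calculation (see \cite{BM}), $\pi_i\THH(\Z_{(p)})=0$ for $0<i<2p-1$. Hence $\pi_{p+2}$ and $\pi_{p+3}$ of $D_nF(Y)$ vanish for $n<p$, and the first two isomorphisms follow.

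The module $(R\otimes H_1Y)^{\otimes p}$ has a basis permuted by $C_p$. Only the fixed basis elements contribute to $H_1$, and each of them involves a single circle. This gives the remaining claims.
\end{proof}

Assembly and linearisation give a map $S^2\wedge A(*)\to P_pF(S^1)$. Let $\ol\Gamma$ be $\pi_{p+2}$ of its cofibre, localised at $p$.

\begin{lemma}
The map $\Gamma\to\ol\Gamma$ is injective.
\end{lemma}
\begin{proof}
Its kernel is the image of $\pi_pA(*)_{(p)}$. Since $p\leq 2p-3$, this group equals $K_p(\Z)_{(p)}$ by \cite{Waldhausen}. Write $p=2k-1$, so that $k$ is even. Then $K_p(\Z)$ is finite, and has $p$-torsion only if $p-1$ divides $k$ \cite[Ch.~VI]{Weibel}. For $p\geq7$ it does not.
\end{proof}

We regard $\Gamma$ as a subgroup of $\ol\Gamma$. A based map $\varphi\colon X\to Z$ now gives a homomorphism
\[
 \tau_\varphi\colon\pi_{p+1}\cS^{top}(X)\xrightarrow{\ \tau\ }\pi_{p+2}\Wh(X)\xrightarrow{\ \varphi\ }\pi_{p+2}\Wh(Z)\to\ol\Gamma .
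\]

\subsection{Homotopy automorphisms}
Fix a handle decomposition of $X$ with no 4-handles and with one 0-handle, containing the basepoint. Let $\ol C(\varphi)$ be the module of the pair $(X,\text{basepoint})$, extended to $R_{S^1}$. It is a differential graded module with one free generator, or \emph{cell}, for each handle of index $1$, $2$ or $3$. For degree reasons its differential is $d_0+d_1$. Here $d_0$ has entries in $R$ and lowers the dimension of cells by one, while $d_1$ goes from 3-cells to 1-cells and its entries contain one letter.

\begin{defn}
The map $\varphi$ is \emph{tame} if $\ol C(\varphi)$ is equivalent to a module of this form with $d_0=0$ or with $d_1=0$.
\end{defn}

\begin{lemma}\label{lem:tame}
Let $\pi_1X\to Q$ and $\beta\in H^2(X;\Z[Q])$ satisfy \textup{(i)} or \textup{(ii)} of Theorem~\ref{thm:C}. Then there is a tame map $\varphi\colon X\to Z$ that induces $\pi_1X\to Q$ and satisfies $\varphi_*a=\langle\beta,a\rangle\in\Z[Q]=\pi_2Z$ for all $a\in\pi_2X$.
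\end{lemma}
\begin{proof}
The given data define a map to the second Postnikov stage of $Z$. It lifts to $Z$ because $X$ has the homotopy type of a 3-complex.

In case (ii) the complex with differential $d_0$ is, over $\Z_{(p)}$, the sum of its free homology and of cancelling pairs of cells. Cancelling them leaves $d_0=0$.

In case (i) let $b\colon S^2\to X$ be dual to $\beta$. The chain map $d_1$ is the first term of a twisted differential, namely the cap product with $\beta$, where $k\in Q$ is read as $kxk^{-1}$ for the letter $x$. By Poincar\'e duality this cap product is chain homotopic to $b_*b^!$, so it factors through
\[
 C_{*-2}(S^2;R)\simeq\Sigma^2R\oplus\Sigma^4R .
\]
The first summand maps to the basepoint of $X$, which has been divided out. The second receives no nonzero map from a free complex of dimension 3. Hence $d_1=d_0H-Hd_0$ for a matrix $H$ whose entries contain one letter. Conjugation by $1+H$ turns the differential into $d_0$ plus terms with at least two letters. Such terms would lower the dimension of cells by at least three, so they vanish.
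\end{proof}

\begin{prop}\label{prop:aut}
If $\varphi$ is tame, then $\tau_\varphi$ vanishes on $\pi_{p+1}\aut_\partial(X)$. It therefore induces a homomorphism $\tau_\varphi\colon\cK(X)\to\ol\Gamma$.
\end{prop}
\begin{proof}
Let $f_t$, for $t\in S^{p+1}$, be a based family of homotopy automorphisms. Join the basepoint by paths to the centres of the handles. The images of these paths under $\varphi f_t$ move all centres to the basepoint of $Z$. They also identify the filtration quotients of $\ol C(\varphi f_t)$ with constant modules $\Sigma^iR_{S^1}^{m_i}$. By $(*)$, the class $\tau_\varphi(f)$ is the image of the family of loops
\[
 \textstyle\sum(-1)^im_i\ \simeq\ [\ol C(\varphi f_t)]\ \overset{f_t}{\simeq}\ [\ol C(\varphi)]\ \simeq\ \sum(-1)^im_i
\]
in $K(R_{S^1})$. We show that its class in $\Gamma$ is zero.

Let $\ol R_Y$ be the quotient of $R_Y$ by the tensors of length greater than $p$. Since $K$-theory preserves connectivity, replacing $R_Y$ by $\ol R_Y$ does not change $P_pF$. So we may extend scalars to $\ol R=\ol R_{S^1}$, which has no homotopy above degree $p$.

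A filtered $\ol R$-module $C_1\to C_2\to C_3$ with the given quotients is specified by attaching maps $\Sigma^{i}\ol R^{m_{i+1}}\to C_i$ for $i=1,2$. As $C_i$ has no homotopy above degree $p+i$, the space of such filtered modules has none above degree $p$. We may therefore assume that the family $\ol C(\varphi f_t)$ is constant. The class in question is then the image of an element of $\pi_{p+1}$ of the automorphism space of $\ol C(\varphi)\otimes\ol R$.

Use a model with $d_0=0$ or $d_1=0$. The element is represented by a matrix $w$ of degree $p+1$ that commutes with the differential. Its entries from $i$-cells to $(i+1)$-cells consist of words with $p$ letters, and those from 1-cells to 3-cells of words with $p-1$ letters. All other entries vanish in $\ol R$.

Let $Y$ be a wedge of $p+1$ circles, with letters $x_0,\dots,x_p$. Write $x_0$ for the letter in the differential, and $x_i$ for the $i$-th letter of each word in $w$. The resulting matrix $w'$ over $\ol R_Y$ still commutes with the differential. If $d_1=0$, this holds because renaming letters is a map of $R$-bimodules. If $d_0=0$, the products of $d_1$ with words of length $p$ vanish in $\ol R_Y$. The remaining parts of $d_1w$ and $wd_1$ act on 1-cells and on 3-cells respectively, so they vanish separately, and renaming preserves each of these two equations.

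Thus $w'$ defines a class in $\Gamma(Y)$, and the fold map takes it to our class. Each projection of $Y$ to a single circle kills $w'$. By Lemma~\ref{lem:Gamma} the class is zero.
\end{proof}

\section{Cabled families}\label{sec:cables}
Let $G$ be cyclic of order $p$ with generator $\sigma$. Give $EG=S^\infty$ its usual cell structure, with one free orbit of cells in each dimension and with skeleta $E^n$. Thus $E^p=S^p$. All embeddings of codimension zero preserve orientations.

\subsection{The model}
Let $U$ be the oriented 4-manifold with one 0-handle $\Delta$ and two 1-handles $g,h$. We use the same letters for the generators of $\pi_1U$. Attach to $U\times[0,1]$ a 1-handle $t$, and then a 2-handle along a curve representing $t\cdot g\,tht^{-1}h^{-1}g^{-1}$, with any framing. This gives a cobordism $W$ from $U$ to a manifold $U'$, relative to the boundary. The projection extends to a map $W\to U$ that kills $t$.

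The Fox derivative at $t=1$ shows that the two handles have incidence number $u$ below. Turned upside down they have indices 3 and 4, and for suitable whiskers and orientations their incidence number is the conjugate $\ol u$:
\begin{equation}\label{eq:u}
 u=1+g(1-h),\qquad \ol u=1+g^{-1}(1-gh^{-1}g^{-1}).
\end{equation}

Let $q\colon\wt U\to U$ be the $G$-cover given by $g\mapsto\sigma$ and $h\mapsto1$. We view $\wt U$ as a thickened graph with vertices $v_i$, edges $g_i$ from $v_i$ to $v_{i+1}$, and loops $h_i$ at $v_i$, for $i\in\Z/p$. Given an embedding $e$ of $\wt U$ into the interior of $X$, insert the corresponding cover of $W$ into $X\times[0,1]$. We obtain a cobordism $W_e$ from $X$ to a manifold $X_e$, with a map $X_e\to X$.

\begin{lemma}\label{lem:product}
If one of the loops $e(h_i)$ is nullhomotopic in $X$, then $W_e$ is a product. So $X_e\to X$ lies in the base component of $\cS(X)$.
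\end{lemma}
\begin{proof}
Let $t_i$ be the lifts of $t$. The attaching curve with index $i-1$ represents $t_{i-1}\cdot g_{i-1}[t_i,h_i]g_{i-1}^{-1}$. If $h_i=1$, it is homotopic to $t_{i-1}$. Homotopic curves in a 4-manifold are isotopic, so this pair of handles cancels. Afterwards $t_{i-1}=1$, so the pair with index $i-2$ cancels, and so on around the cycle.
\end{proof}

Call a map $\wt U\to X$ \emph{admissible} if it kills all the $h_i$. The construction commutes with deck transformations, so it defines a map $\Emb^{ad}(\wt U,X)_{hG}\to\cS(X)$. By the composition formula,
\[
 \tau(X_e\to X)=\tau(X_e\to W_e)-\tau(X\to W_e).
\]
By $(*)$, each term is given by the centres of $2p$ handles and the contractibility of a module with $2p$ cells. The two modules are odd suspensions of the cones of the $p\times p$ matrices that $\ol u$ and $u$ define on the cover. These data make sense for any admissible map. So the torsion factors through a map
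\begin{equation}\label{eq:tauhat}
 \hat\tau\colon\Map^{ad}(\wt U,X)_{hG}\to\cW(X).
\end{equation}

\subsection{Cabling}
The 0-handle $\Delta$ has four attaching discs, each identified with $D^3$. For $S\subseteq G$ let $\cC_S$ be the space of embeddings of $S\times D^3$ into the interior of $D^3$. Let $\cT_S$ be the space of embeddings $S\times\Delta\to\Delta$ that take each copy of an attaching disc into the interior of that disc, are transverse to the boundary there, and take everything else into the interior of $\Delta$. Restriction is a fibration $\cT_S\to\cC_S^4$.

Write $\cC=\cC_G$. Let $\cA$ be the space of embeddings $\wt U\to U$ that restrict to an element of $\cT_G$ on the 0-handles, and over both 1-handles are products with one cross-section $z\in\cC$. The map $\cA\to\cC$ is a $G$-equivariant fibration. It is the pullback of $\cT_G\to\cC^4$ along $z\mapsto(z,z,z,\sigma^{\pm1}z)$, where the shift occurs at the terminal end of $g$.

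\begin{prop}\label{prop:cable}
There are $G$-maps $f\colon E^{p-1}\to\cA$ and $z\colon E^p\to\cC$ such that $f$ covers the restriction of $z$.
\end{prop}
\begin{proof}
Let $S\mapsto\cX_S$ be either of the cubes $\cC_S$ and $\cT_S$. Put $L\cX=\holim_{S\neq G}\cX_S$, and consider the maps
\[
 m_S\colon\cX_S\to\holim_{S'\subsetneq S}\cX_{S'} .
\]
By \cite[Thm.~B]{GK}, the cube of embeddings of $r\geq2$ manifolds of relative handle dimension $k\leq d-3$ in a $d$-manifold is $(3-d+r(d-k-2))$-cartesian. Taking $(d,k)=(3,0)$ shows that $m_S$ is $|S|$-connected for $\cC$. The fibres of $\cT_S\to\cC_S^4$ form a cube with $(d,k)=(4,1)$, so $m_S$ is $(|S|-1)$-connected for $\cT$. Both statements also hold for $|S|=1$.

Filter $L\cX$ by the cardinality of $S$, starting from $\cX_\emptyset=*$. Each step is a pullback of the product of the $m_S$ with $|S|$ fixed. Since $p$ is prime, $G$ permutes these factors freely. So on homotopy fixed points each step is a pullback of a product of maps $m_S$. Hence $(L\cT)^{hG}$ is nonempty and $(L\cC)^{hG}$ is connected.

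Choose a $G$-map $EG\to L\cT$. As $\cT_G\to L\cT$ is $(p-1)$-connected, this map lifts equivariantly over $E^{p-1}$. Its four restrictions $EG\to L\cC$ are equivariantly homotopic. As $\cC\to L\cC$ is $p$-connected, they lift to a $G$-map $z\colon E^p\to\cC$, and lifts over $E^{p-1}$ are unique up to equivariant homotopy. Moreover $\sigma^{\pm1}z$ is equivariantly homotopic to $z$, by the circle action on $S^p$. Using the fibration $\cT_G\to\cC^4$, we can now deform the map $E^{p-1}\to\cT_G$ into the required $f$.
\end{proof}

Let $\cH$ be the space of maps $\wt U\to U$ that send each handle and each attaching disc into the one it covers. It is a contractible $G$-space containing $\cA$ and the fixed point $q$.

\subsection{Sweeping}\label{subsec:sweeping}
Let $a\in\pi_2X$ and $\gamma\in\pi_1X$. Let $\Pi$ be a regular neighbourhood of a generically immersed sphere representing $2a$, and let $V=S^1\times D^2\times[0,2]$ be a neighbourhood of a circle representing $\gamma$. Join them to a boundary sum $N=V\natural\Pi\subseteq X$, in such a way that the based classes are $2a$ and $\gamma$. The class $\fa$ of the sphere generates $\pi_2N$ as a $\pi_1N$-module, and $w_2(\fa)=0$. Split $V$ into halves $V_0$ and $V_1$ along the last coordinate, with $\Pi$ attached to $V_0$, and put $N_0=V_0\natural\Pi$.

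\begin{lemma}
There is an orientation preserving diffeomorphism $\iota$ of $N$ that is the identity on $V$ and on $\pi_1N$, and has $\iota_*\fa=-\fa$.
\end{lemma}
\begin{proof}
The manifold $\Pi$ is a self-plumbing of a disc bundle over $\CP^1$. Put the plumbing points on $\mathbb{RP}^1$. In coordinates defined over the reals, glue by $(z,w)\mapsto(w,z)$ or by $(z,w)\mapsto(\ol w,\ol z)$, according to the sign. Then complex conjugation descends to $\Pi$. It preserves the orientation of $\Pi$ and reverses that of the sphere. Its fixed surface is connected and contains the image of $\mathbb{RP}^1$, which carries $\pi_1\Pi$. Isotope it to the identity near a fixed point in $\partial\Pi$, and form the boundary sum there.
\end{proof}

Let $e\colon\wt U\to V_0$ be an admissible embedding. Let $\cB\subseteq V_0$ be a union of disjoint balls that contains the vertices and cuts $e(\wt U)$ into thickened arcs. Write $\Lambda=\Lambda(e,\cB)$ for the fundamental group of the space of embeddings of these arcs in $N_0\smallsetminus\cB$, relative to their ends. Recording the sphere swept out by each arc gives a homomorphism
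\[
 \sw\colon\Lambda\to\bigoplus_{\text{arcs}}\pi_2N ,
\]
where the arcs are joined to the basepoint inside $V_0$.

\begin{lemma}\label{lem:Dax}
The map $\sw$ is surjective. Its kernel is generated by finger moves and is fixed elementwise by $\iota$.
\end{lemma}
Here a \emph{finger move} drags a piece of one arc along a path and swings it around a meridian sphere of an arc, as in the realisation map of \cite{K-Dax}.
\begin{proof}
Surjectivity follows from immersion theory and general position, since $w_2$ vanishes on $\pi_2N$. Passing from thickened arcs to their cores is injective on $\pi_1$, since $\pi_2SO(3)=0$. So the kernel is the image of $\pi_2(\Imm,\Emb)$ for the cores. By Dax's theorem \cite{Dax} (see \cite{KT,K-Dax} for one arc), this group is generated by finger moves. Its elements are determined by counting double points with their signs, the pairs of arcs involved, and their group elements. The diffeomorphism $\iota$ preserves all these data.
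\end{proof}

Let $\cL$ be the space of loops $(e_s)$ of admissible embeddings $\wt U\to N_0$ with $e_0(\wt U)\subseteq V_0$. Let $\cM$ be the space of loops of admissible maps $\wt U\to N$. We turn elements of $\cL$ into based loops in $\cS(N)$ by subtracting their initial values inside $V_1$.

Under stacking, the base component of $\cS(V_0)$ is a connected $H$-space. So there is a map $\kappa$ from it to $\cS(V_1)$, together with a nullhomotopy of $x\mapsto x\cup\kappa(x)\in\cS(V)$. This nullhomotopy turns
\[
 s\mapsto(N_0)_{e_s}\cup\kappa\big((V_0)_{e_0}\big)
\]
into a based loop $\Psi(e_s)$. It also identifies $\tau\kappa(x)$ with $-\tau(x)$. We obtain a square with a preferred homotopy
\begin{equation}\label{eq:square}
\begin{CD}
 \cL_{hG} @>\Psi>> \Omega\cS(N)\\
 @VVV @VV{\Omega\tau}V\\
 \cM_{hG} @>\Theta>> \Omega\cW(N),
\end{CD}
\end{equation}
where $\Theta(m_s)$ is the loop $s\mapsto\hat\tau(m_s)-\hat\tau(m_0)$. The square is compatible with concatenation of loops that have the same initial point.

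\begin{lemma}\label{lem:Brunnian}
For every $\ell\in\Lambda$ the class $\Psi(\ell)\in\pi_1\cS(N)$ is trivial.
\end{lemma}
\begin{proof}
It suffices to treat the case in which $\cB$ consists of small balls around the vertices. After an isotopy of $V_0$, each loop $e(h_i)$ lies in a small ball $B_i$, and these balls are disjoint. By Lemma~\ref{lem:Dax}, the group $\Lambda$ is generated by sweeps of single arcs and by finger moves. Each generator involves at most two arcs, so it can be performed away from some $B_i$. It then extends to a loop of embeddings of $e(\wt U)\cup B_i$. On this manifold the inserted structure is trivial, by Lemma~\ref{lem:product}.
\end{proof}

Consider a map $S^{p-1}\to\cL$ that $\Psi$ takes to the identity component, together with a nullhomotopy in $\cM$. By \eqref{eq:square} this \emph{relative sphere} has a class
\[
 \omega\in\pi_p\big(\Omega\cW(N),\Omega\cS(N)\big).
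\]
As $\Omega\tau$ is a loop map, $\omega$ is invariant under free homotopy, and hence under $\sigma$. It is also additive under concatenation.

Let $\alpha$ be a based $(p-1)$-sphere of embeddings that differ from $e$ only inside one ball $B$ of $\cB$, and let $\ell\in\Lambda$. Performing both at once gives a map $\alpha\times\ell\colon S^{p-1}\to\cL$. Contracting $\alpha$ through maps into $B$ makes it a relative sphere, by Lemma~\ref{lem:Brunnian}. Put
\[
 \langle\alpha,\ell\rangle=\omega(\alpha\times\ell)-\omega(\alpha\times\iota\ell).
\]

\begin{lemma}\label{lem:pairing}
This pairing has the following properties.
\begin{enumerate}
\item[(a)] It is additive in each variable, and depends on $\ell$ only through $\sw(\ell)$.
\item[(b)] It does not change if all data are precomposed with $\sigma$, or are moved by an isotopy supported in $V_0$.
\item[(c)] It vanishes if $\ell$ is nullhomotopic through embeddings that agree with $e$ on $e^{-1}(B)$ and keep the rest of $\wt U$ outside $B$.
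\end{enumerate}
\end{lemma}
\begin{proof}
Additivity in $\alpha$ holds since $\alpha\mapsto\alpha\times\ell$ is induced by a map of pairs. Additivity in $\ell$ is additivity under concatenation. If $\sw(\ell)=0$ then $\iota\ell=\ell$ by Lemma~\ref{lem:Dax}, which completes (a). Parts (b) and (c) follow from the invariance of $\omega$, since $\iota$ is the identity on $V_0$.
\end{proof}

\subsection{The last cell}
Choose an embedding $j\colon U\to V_0$ with $j_*g=\gamma$ and $j_*h=1$. Choose a loop $y=(j_s)$ of embeddings $U\to N_0$, based at $j$, that moves only the handle $h$ and makes it sweep out $\fa$. The concatenation
\[
 y'=(j'_s)=y\cdot(\iota y)^{-1}
\]
is a loop of the same kind, in which $h$ sweeps out $2\fa$. Composing it with $f$ gives a $G$-map $E^{p-1}\to\cL$. Composing it with $q$ gives a fixed point of $\cM$, and so a map $\Theta'\colon BG\to\Omega\cW(N)$. Since $\cH$ is contractible, \eqref{eq:square} shows that $\Psi$ lifts $\Theta'$ to $\Omega\cS(N)$ over $E^{p-1}/G$.

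\begin{prop}\label{prop:extend}
This lift of $\Theta'$ extends over $E^p/G$.
\end{prop}
\begin{proof}
Let $\xi$ be a $p$-cell of $E^p$. The obstruction is $\omega$ of the relative sphere $y'\circ f|_{\partial\xi}$, with the nullhomotopy coming from $\cH$.

\emph{Step 1: the obstruction as a pairing.}
Base $E^{p-1}$ at a vertex $*$, put $e=j\circ f(*)$, and let $\cA_0$ be the fibre of $\cA$ over $z(*)$. The pair $(z,f)$ induces a homomorphism
\begin{equation}\label{eq:cells}
 \Z[G]\,\xi=\pi_p(E^p,E^{p-1})\to\pi_p(\cC,\cA)\cong\pi_{p-1}\cA_0 .
\end{equation}
Let $\alpha$ be the image of $\xi$. It is homotopic in $\cA$ to $f|_{\partial\xi}$. We regard elements of $\cA_0$, composed with $j$, as embeddings that differ from $e$ only inside $\cB=j(\Delta)$. Let $\wt y\in\Lambda(e,j(\Delta))$ be the loop $y\circ f(*)$. By additivity under concatenation the obstruction is $\langle\alpha,\wt y\rangle$.

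\emph{Step 2: reduction to one strand.}
An edge of $E^1$ gives a path in $\cA$ from $\sigma f(*)$ to $f(*)$. Extend it to an isotopy of $V_0$ that preserves the handles of $j(U)$ and is a product over the 1-handles. Let $\sigma_\#$ denote the action of $\sigma$ followed by this isotopy. The map \eqref{eq:cells} takes $\sigma$ to $\sigma_\#$. Since $\sum_i\sigma^i\xi$ is the fundamental class of $S^p$, we get
\[
 \sum_{i=0}^{p-1}\sigma_\#^i\alpha=\partial[z],
\]
where $\partial\colon\pi_p\cC\to\pi_{p-1}\cA_0$ is the connecting map.

In $\wt y$ each $h_i$ sweeps out $\fa$, and the $g_i$ stay fixed. Choose $\ell_0\in\Lambda$ that moves only $h_0$, makes it sweep out $\fa$, and avoids the handle $j(g)$. Then $\sw(\wt y)=\sum_i\sw(\sigma_\#^{-i}\ell_0)$. By Lemma~\ref{lem:pairing}(a) and (b),
\[
 \langle\alpha,\wt y\rangle=\sum_i\langle\alpha,\sigma_\#^{-i}\ell_0\rangle
 =\sum_i\langle\sigma_\#^i\alpha,\ell_0\rangle=\langle\partial[z],\ell_0\rangle .
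\]

\emph{Step 3: braids.}
The adjoint of $[z]\in\pi_p\cC$ is a $(p-1)$-sphere of braids in $D^3\times[0,1]$, each with $p$ thickened strands. The class $\partial[z]$ inserts these braids in a collar of each of the four attaching discs of $\Delta$. Read along either 1-handle, they appear once before the handle and once, inverted, after it. So $\langle\partial[z],\ell_0\rangle$ is a sum of four terms. The two terms for $g$ cancel: slide the braids through $j(g)$, which $\ell_0$ avoids.

For the other two terms, slide the braids to a ball $B$ in the middle of $j(h)$, and call the resulting sphere of embeddings $\mu$. The ball $B$ cuts each $h_i$ into an initial arc $h_i'$ and a final arc $h_i''$. Let $\cB$ now consist of $B$ and small balls around the vertices. For an arc $\varepsilon$ put $[\varepsilon]=\langle\mu,\ell\rangle$, where $\sw(\ell)$ is $\fa$ on $\varepsilon$ and zero on the other arcs.

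This does not depend on the path in $V_0$ from $\varepsilon$ to the basepoint. Indeed, rotating the inside of $V_0$ once around $S^1$ returns $e$ and $\mu$ to themselves and multiplies $\sw(\ell)$ by $\gamma^{\pm1}$, so Lemma~\ref{lem:pairing}(b) applies. The sweep of $h_0$ happens after the braids in one of our two terms, and before them in the other. Hence
\[
 \langle\partial[z],\ell_0\rangle=\pm\big([h_0'']-[h_0']\big).
\]

\emph{Step 4: two relations.}
Since $w_2(\fa)=0$, the ball around $v_0$ can be moved in a 2-sphere family that represents $\fa$ and avoids the other balls. The connecting map of the restriction fibration takes this family to an element of $\Lambda$. In it the two arcs leaving $v_0$ sweep out $\pm\fa$, and the two arcs entering $v_0$ sweep out $\mp\fa$. By Lemma~\ref{lem:pairing}(c),
\[
 [h_0']-[h_0'']+[g_0]-[g_{-1}]=0 .
\]
Finally, $\sigma$ acts on $S^p$ with degree one, so $\sigma_\#$ fixes $[z]$ and hence the class of $\mu$. It permutes the edges $g_i$ cyclically. By Lemma~\ref{lem:pairing}(b) we have $[g_0]=[g_{-1}]$. Thus $[h_0']=[h_0'']$, and the obstruction vanishes.
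\end{proof}

The space $\Sigma BG$ is a wedge of $p-1$ simply connected spaces, whose lowest homology groups lie in degrees $2,4,\dots,2p-2$ \cite{Holzsager}. So there is a map
\[
 \rho\colon S^{p+1}\to\Sigma(E^p/G)\subseteq\Sigma BG
\]
that represents a generator of $H_{p+1}(\Sigma BG)=\Z/p$. Fix one. Composing it with the adjoint of the lift from Proposition~\ref{prop:extend}, and extending from $N$ to $X$ by the identity, we obtain
\[
 \eta_\gamma\in\pi_{p+1}\cS(X).
\]

\subsection{Computing the torsion}
We first define a homomorphism $\tr\colon\Gamma\to\F_p[Q]$. Let $L$ be $\pi_{p+1}$ of the multilinearised $p$-th cross effect of $F$, evaluated at $p$ circles with letters $x_1,\dots,x_p$. By \eqref{eq:LM} this is its lowest homotopy group, and the next one vanishes. So $\Gamma=H_1(\Sigma_p;L)$.

The Dennis trace maps $L$ to the multilinear part of $HH_{p+1}(R_Y)$, where $Y$ is the wedge of these circles. Since $R_Y$ is a tensor algebra on a free bimodule, this part is the free $\Z_{(p)}$-module on the cyclic words
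\[
 x_{i_1}q_1x_{i_2}q_2\cdots x_{i_p}q_p,\qquad q_1,\dots,q_p\in Q,
\]
in which each letter occurs once. The basis element for a word $w$ is its image under Connes's operator, which is the trace of the unit $1+w\in\pi_pGL_1(R_Y)$. As a $\Sigma_p$-module this part is induced from the $G$-module $\Z_{(p)}[Q^p]$. We get
\[
 \tr\colon\Gamma=H_1(\Sigma_p;L)\to H_1(G;\Z_{(p)}[Q^p])\cong\F_p[Q],
\]
where $[k]$ corresponds to the word $x_1kx_2k\cdots x_pk$.

\begin{prop}\label{prop:value}
Let $\varphi\colon X\to Z$ satisfy $\varphi_*a=\sum n_kk$. Then $\tau_\varphi(\eta_\gamma)$ lies in $\Gamma$, and $\tr\tau_\varphi(\eta_\gamma)=c\cdot v(\gamma)$ for a constant $c\in\F_p^\times$ that depends only on $p$.
\end{prop}
\begin{proof}
Given $\delta\in Q$ and $\lambda=\sum l_kk\in\Z[Q]$, define $h_\lambda\colon Y\to\Omega Z_Y$ by $y\mapsto\prod_k(kyk^{-1})^{l_k}$, for some fixed order of the factors. For $(y_i)\in Y^G$ consider the automorphism of $R_Y[G]$ with matrix
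\[
 1+\sigma\cdot\mathrm{diag}\big(\delta(1-h_\lambda(y_i))\big).
\]
This family is $G$-equivariant, and is the identity at the basepoint. So it defines a map of spectra, natural in $Y$,
\[
 \theta(\delta,\lambda)\colon\Sigma^\infty\big((Y^G)_{hG}/BG\big)\to\Sigma^{-1}F(Y).
\]
For $Y=S^1$, precompose with the diagonal and with $\rho$, viewed as a stable map to $S^1\wedge BG_+$. Call the resulting class $\vartheta(\delta,\lambda)\in\Gamma$.

Along the loop of maps $\varphi j'_s\colon U\to Z$, the circle $g$ is constantly $\gamma$, and $h$ traces out $h_\lambda$ for $\lambda=\varphi_*(2\fa)=4\sum n_kk$. The centres of the handles do not move. So by \eqref{eq:tauhat}, the class $\tau_\varphi(\eta_\gamma)$ is, up to a fixed sign, the difference of the classes given by the automorphisms $u$ and $\ol u$. The first is $\vartheta(\gamma,\lambda)$. By \eqref{eq:u}, the second arises from the first on replacing $\gamma$, $\lambda$, $\sigma$ by $\gamma^{-1}$, $-\gamma\lambda$, $\sigma^{-1}$. In particular, $\tau_\varphi(\eta_\gamma)\in\Gamma$.

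We now compute $\tr\vartheta(\delta,\lambda)$. The source of $\theta$ splits naturally as the sum of $\Sigma^\infty(Y^{\wedge G})_{hG}$ and of copies of $\Sigma^\infty Y^{\wedge n}$ with $0<n<p$. For $Y=S^1$ the latter have no $p$-local homotopy in degree $p+1$, while the former has $H_1(G)=\Z/p$ there. On homology the diagonal induces the cap product $H_p(G)\to H_1(G)$ with the Euler class of the reduced regular representation, which is an isomorphism. So $\rho$ gives a generator of $H_1(G)$, determined by its homology class.

The first summand is $p$-homogeneous, so its map to $P_pF$ factors through $D_pF$ and is determined by the map of multilinearised cross effects \cite{Goodwillie}. Therefore $\vartheta(\delta,\lambda)$ is the image of that generator under the map $H_1(G;\Z)\to H_1(\Sigma_p;L)$ given by one $G$-invariant element of $L$. This element is the multilinear part of the nonequivariant family of matrices over $(S^1)^G$.

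By row and column operations, this family has the same class as the family of units $1\pm\prod_i\delta(1-h_\lambda(y_i))$. So its trace is, up to sign,
\[
 \sum_{k_1,\dots,k_p}l_{k_1}\cdots l_{k_p}\;
 x_1(k_1^{-1}\delta k_2)\,x_2(k_2^{-1}\delta k_3)\cdots x_p(k_p^{-1}\delta k_1).
\]
The nonconstant sequences $(k_i)$ form free $G$-orbits, and contribute nothing to $H_1(G;\Z_{(p)}[Q^p])$. Since $l_k^p=l_k$ in $\F_p$, we find
\[
 \tr\vartheta(\delta,\lambda)=c_0\sum_kl_k[k^{-1}\delta k]
\]
for a unit $c_0$ depending only on $p$.

Replacing $\sigma$ by $\sigma^{-1}$ acts on $H_p(G)$ by $(-1)^{(p+1)/2}$, which is $1$ because $p\equiv3\pmod4$. So $u$ contributes $4c_0\sum n_k[k^{-1}\gamma k]$, and $\ol u$ contributes $-4c_0\sum n_k[k^{-1}\gamma^{-1}k]$. Their difference is $4c_0\,v(\gamma)$.
\end{proof}

\section{Closing up}\label{sec:closed}
To pass to closed manifolds we need one fact about evaluation maps.

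\begin{lemma}\label{lem:Gottlieb}
If $M$ is closed and $\pi_2M\neq0$, then evaluation $\pi_{p+1}\aut(M)\to\pi_{p+1}(M)\otimes\Z_{(p)}$ is zero.
\end{lemma}
\begin{proof}
The image consists of Gottlieb elements of the universal cover $\wt M$, which has finite category. As $p+1$ is even, these vanish rationally \cite[Prop.~28.8]{FHT}. It remains to see that $\pi_{p+1}\wt M$ has no $p$-torsion.

If $\pi$ is finite, then $\Omega\wt M$ is a weak product of $S^1$ and loop spaces of spheres, by \cite{BT} and the Hilton--Milnor theorem. If $\pi$ is infinite, then $H_4\wt M=0$ and $H_3\wt M=H^1_c\wt M$ is free. The group $H_2\wt M=H^2_c\wt M$ is torsion-free, because $H^1_c$ with any coefficients is given by locally constant functions on the ends modulo constants. So $\wt M$ is a wedge of Moore spaces, and a filtered homotopy colimit of finite wedges of 2-spheres and 3-spheres. In both cases there is no $p$-torsion below degree $2p$.
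\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We may assume $\pi_2M\neq0$. Put $X=M$ if $\partial M\neq\emptyset$, and otherwise $X=M\smallsetminus\mathrm{int}\,D^4$. The assumption (i) or (ii) passes to $X$. Choose a tame map $\varphi$ as in Lemma~\ref{lem:tame}. Let $\Xi_\gamma\in\pi_p\Diff_\partial(X)$ be the image of $\eta_\gamma$ under the connecting map, and extend it to $M$ by the identity. It is trivial in $\pi_p\aut_\partial(X)$.

Let $x=\sum m_\gamma\Xi_\gamma\in\cK(X)$. By Propositions~\ref{prop:aut} and~\ref{prop:value},
\[
 \tau_\varphi(x)\in\Gamma,\qquad \tr\tau_\varphi(x)=c\sum m_\gamma v(\gamma).
\]
Suppose that $x$ vanishes in $\pi_p\Homeo_\partial(M)\otimes\Z_{(p)}$. We must show that $\tau_\varphi(x)=0$, and we may multiply $x$ by integers prime to $p$. If $X=M$ we are done, so let $M$ be closed.

Isotopy extension \cite{EK} gives a fibration sequence
\[
 \Homeo_\partial(X)\to\Homeo(M)\to\Emb^{top}(D^4,M)
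\]
over the space of locally flat embeddings. So $x$ is the boundary of some $\zeta\in\pi_{p+1}\Emb^{top}(D^4,M)$. Since $x$ is trivial among based homotopy automorphisms of $M$, the centres of the discs in $\zeta$ form a class in the image of evaluation. By Lemma~\ref{lem:Gottlieb} we may assume that this class is zero. Shrinking the discs, we can then deform $\zeta$ into a ball slightly larger than $D^4$. Hence $x$ comes from $\pi_p\Homeo_\partial(S^3\times[0,1])$, for a collar of $\partial X$.

The group $\pi_p\aut_\partial(S^3\times[0,1])\cong\pi_{p+1}S^3\oplus\pi_{p+4}S^3$ vanishes $p$-locally, since $p+4<2p$. So we may assume that $x$ comes from $\pi_{p+1}\cS^{top}(S^3\times[0,1])$. Then $\tau_\varphi(x)$ lies in the image of $\pi_{p+2}\Wh(S^3)$ under $\varphi|_{S^3}$.

Let $\nu\colon Z\to Z$ be induced by a reflection of $S^1$. It acts by $-1$ on $\pi_2Z$. The group $\pi_3Z$ is generated by Hopf maps and Whitehead products of 2-spheres, so $\nu$ acts trivially on it. Thus $\nu\varphi|_{S^3}\simeq\varphi|_{S^3}$, and $\nu$ fixes $\tau_\varphi(x)$. By Lemma~\ref{lem:Gamma} it acts by $-1$ on the $\F_p$-vector space $\Gamma$. Therefore $\tau_\varphi(x)=0$.
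\end{proof}

\end{document}
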